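# Non-integrable dimers: Electric correlations for all values of the charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider close-packed dimers on the square lattice, with any tilt in the liquid phase and any weak local interaction. Giuliani, Mastropietro and Toninelli showed that the height difference at distance $R$ has variance $(\nu/\pi^2)\log R$ and bounded higher cumulants. We determine the sharp asymptotics of its whole characteristic function, the electric correlator, with a non-zero amplitude and a power-law error. The result includes the endpoint charge $\pi$, which is the estimate they identified as missing for the Kadanoff relation $X_p=X_e/4$. It also gives a local limit theorem that extends into the large deviation regime. The proof removes the two vortices created by the observable through a chiral rotation of the lattice fermions.

## 1. Introduction

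The Coulomb gas picture of two-dimensional critical systems predicts that one number, the stiffness of a height field, fixes all the critical exponents. For determinantal dimers the stiffness does not depend on the edge weights [KOS]. For weakly interacting dimers it does, and the main theorem of Giuliani, Mastropietro and Toninelli [GMT] identifies it. The height difference between two faces at distance $R$ has variance $(\nu/\pi^2)\log R+O(1)$, where $2\nu$ is the anomalous exponent of the dimer-dimer correlation. Each higher cumulant stays bounded.

The basic observables of the Coulomb gas are, however, the exponentials of the height. The prediction is
$$\mathbb E\,e^{i\alpha(h_x-h_y)}\approx R^{-\nu\alpha^2/2\pi^2},\qquad |\alpha|\le\pi. \tag{1.1}$$
The case $\alpha=\pi$ is left open in [GMT, (1.2)]. As explained there, it yields Kadanoff's relation $X_p=X_e/4$ [K] through the duality between the 6-vertex and Ashkin–Teller models. Bounds on individual cumulants do not give (1.1) for any fixed $\alpha\neq0$. The difficulty is that the observable is non-local in the fermionic variables, see [GT].

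**Main Theorem.** *In a weakly interacting dimer model, for every $|\alpha|<\pi$, the characteristic function of the centered height difference is asymptotic to a non-zero constant times $R^{-\nu\alpha^2/2\pi^2}$. Here $R$ is the distance in the metric of the limiting Gaussian field. Uniformly up to and including $\alpha=\pi$, it is the sum of two such terms, with charges $\alpha$ and $\alpha-2\pi$. The smallness condition on the interaction does not depend on $\alpha$.*

By periodicity this covers every real charge. Theorem 1 gives the precise statement, which also allows complex charges.

In the Grassmann representation, the observable creates a magnetic vortex at each of the two faces. We multiply the fermions near the two Fermi points by reciprocal powers of the distance from the vortices. For a suitable power, what remains of the vector potential is irrelevant in the Renormalization Group (RG) sense. The only divergent part of the free energy is then quadratic in $\alpha$, so it is determined by the variance. Near $\alpha=\pi$, one operator at each vortex becomes marginal. We cancel it with a local insertion, and we then use the periodicity in $\alpha$ to recover the original observable.

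### 1.1. Related works

For determinantal dimers, (1.1) is due to Pinson [P] for small charges and to Dubédat [Du1] for $|\alpha|<\pi$; see [Du2] for $\alpha=\pi$. Along a lattice direction it is a Fisher–Hartwig problem [DIK]. The sum over shifted charges goes back to Haldane's harmonic expansion [Ha], and it also appears in Falco's work on the Coulomb gas [Fa].

For interacting dimers, [GMT17] treats exponentials of the height after smoothing on a macroscopic scale. The RG analysis has since been extended to non-planar graphs [GRT], to the frozen boundary [GMRT], and to interactions that are only typically small [LL]. Gaussian limits for the untilted 6-vertex model are obtained in [DKLM, ADHLM, OA1], and [CX] studies the polarization at the Potts point. Spin correlations of perturbed Ising models, where the interaction is irrelevant, are studied in [CGG, OA2]. To our knowledge, none of these works gives (1.1) for non-integrable dimers.

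Removing a gauge field by a chiral rotation is a classical device in the continuum Schwinger model [RS]. Our choice of counterterms is the usual stable manifold argument, as in [Br]. The control of the translation-invariant flow is taken from [GMT].

### 1.2. Organization of the article

Section 2 states the results, and Section 3 collects what we use from the construction in [GMT]. Section 4 proves the theorems, assuming a proposition on correlations with local insertions. Section 5 proves that proposition. The appendices contain a cluster expansion bound and the computation at $\lambda=0$.

## 2. Model and main results

### 2.1. Definition of the model

We use the conventions of [GMT]. Black and white vertices of the square lattice are each labelled by $x\in\mathbb Z^2$. An edge of type $r=1,\dots,4$ joins the black vertex $x$ to the white vertex $x+v_r$, where
$$v_1=(0,0),\quad v_2=(-1,0),\quad v_3=(-1,-1),\quad v_4=(0,-1).$$
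It has weight $t_r>0$, with $t_4=1$. Let $1_e$ be the occupation variable of $e$. The height $h$ is defined on faces. It changes by $\pm(1_e-1/4)$ when $e$ is crossed with its white endpoint on the right/left.

On the torus of even side $L$, the measure $\mathbb P_{L,\lambda}$ gives a perfect matching $M$ a weight proportional to
$$\prod_{e\in M}t_{r(e)}\;\exp\Big(\lambda\sum_xf(\tau_xM)\Big),$$
where $f$ is a fixed real local function and $\tau_x$ is the translation by $x$. Put $(K_1,\dots,K_4)=(t_1,it_2,-t_3,-i)$ and $\mu(k)=\sum_rK_re^{-ik\cdot v_r}$. As in [GMT], we assume that $\mu$ has two distinct simple zeros $p^\pm$. The maps $D_\omega(B)=B\cdot\nabla\mu(p^\omega)$ are then bijections from $\mathbb R^2$ to $\mathbb C$, and $D_-=-\overline{D_+}$ on $\mathbb R^2$.

For small $\lambda$, Theorems 1 and 2 of [GMT] give the following. Local expectations converge as $L\to\infty$ to a limit $\mathbb E_\lambda$, which is continuous in $\lambda$, and dimer-dimer covariances tend to zero at infinity. There are $\nu=1+O(\lambda)$ and a linear bijection $\bar\phi:\mathbb R^2\to\mathbb C$ such that
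$$\mathrm{Cov}\big(h(\eta_1)-h(\eta_2),h(\eta_3)-h(\eta_4)\big)=\frac{\nu}{2\pi^2}\log\frac{|\bar\phi(\eta_4-\eta_1)\bar\phi(\eta_3-\eta_2)|}{|\bar\phi(\eta_4-\eta_2)\bar\phi(\eta_3-\eta_1)|}+O\big((1+d)^{-1/2}\big). \tag{2.1}$$
Here $d$ is the least distance between the four faces, and vanishing factors are read as $1$. The map is $\bar\phi(x)=x_1\partial_2\mu(p^+)-x_2\partial_1\mu(p^+)+O(\lambda|x|)$.

### 2.2. Main results

Let $\bar h$ be the centered height. Fix two faces $\eta,\eta'$ adjacent to the black vertex $0$, and set
$$X_x=\bar h(\eta+x)-\bar h(\eta'),\qquad \varpi_x=e^{2\pi iX_x}.$$
Every height difference has this form, up to translation and centering. The values of $X_x$ lie in one coset of $\mathbb Z$, so the phase $\varpi_x$ is not random.

**Theorem 1.** *For every $T>0$ there are $\lambda_0,\delta,\theta>0$ with the following property. If $|\lambda|\le\lambda_0$, there is a function $\mathcal C=\mathcal C^{\eta,\eta'}_\lambda$, analytic and nowhere zero on*
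$$\mathcal D=\{|\Re s|<\tfrac12+\delta,\ |\Im s|<T\},$$
*such that, uniformly for $|\Re s|\le\frac12$ and $|\Im s|<T$,*
$$\mathbb E_\lambda e^{2\pi isX_x}=\sum_{k\in\mathbb Z:\ s+k\in\mathcal D}\frac{\mathcal C(s+k)\,\varpi_x^{-k}}{|\bar\phi(x)|^{2\nu(s+k)^2}}+O\big(|x|^{-2\nu\Re(s^2)-\theta}\big). \tag{2.2}$$

The sum has two terms when $|\Re s|>\frac12-\delta$, and one term otherwise.

**Theorem 2.** *In the same setting, let $\rho$ be the mean slope of $h$ and $v=(\nu/\pi^2)\log|\bar\phi(x)|$.*

1. *If $\eta=\eta'$, then $\mathcal C(1/2)>0$ and, for $x_1+x_2$ even,*
$$\mathbb E_\lambda e^{i\pi(h(\eta+x)-h(\eta))}=\frac{2\,\mathcal C(1/2)\cos(\pi\rho\cdot x)+O(|x|^{-\theta})}{|\bar\phi(x)|^{\nu/2}}. \tag{2.3}$$
2. *For $n\ge3$, the $n$-th cumulant of $X_x$ equals $(2\pi i)^{-n}(\log\mathcal C)^{(n)}(0)$, with an error at most $C^nn!\,|x|^{-\theta}$.*
3. *Uniformly over real $y$ with $e^{2\pi iy}=\varpi_x$ and $|y|\le\pi Tv$,*
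$$\mathbb P_\lambda(X_x=y)=\frac{e^{-y^2/2v}}{\sqrt{2\pi v}}\Big[\mathcal C\Big(\frac{-iy}{2\pi v}\Big)+O(1/v)\Big].$$

**Remark 1.** The parity condition in (2.3) says that the height difference is an integer. At zero tilt, (2.3) is the asymptotic relation conjectured in [GMT, (1.2)]. At non-zero tilt, that relation must be corrected by the oscillating factor.

**Remark 2.** One value of $\lambda_0$ serves all real charges, but our $\lambda_0$ depends on the bound $T$ on the imaginary part. We do not treat monomer correlations, and we do not revisit the duality with the Ashkin–Teller model.

## 3. Grassmann integral representation

For an edge $e$ of type $r$ with black endpoint $x$, let $E_e=K_r\psi_x^+\psi^-_{x+v_r}$. For a set of edges $P$, let $1_P=\prod_{e\in P}1_e$. Each of the four periodic or antiperiodic boundary conditions on $\psi$ determines signs $\mathrm{sgn}(M)$ such that, for all complex $b_P$,
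$$\sum_M\mathrm{sgn}(M)\prod_{e\in M}t_{r(e)}\,e^{\sum_Pb_P1_P}=\int D\psi\,e^{-\sum_eE_e+V},\qquad V=\sum_{\mathcal P}\prod_{P\in\mathcal P}(e^{b_P}-1)\prod_{e\in\cup\mathcal P}(-E_e). \tag{3.1}$$
The last sum is over collections of sets that are connected by overlaps. To see this, expand $\prod_P(1+(e^{b_P}-1)1_P)$, group overlapping sets, and use $E_e^2=0$. This is the proof of [GMT, Proposition 1], and it does not use translation invariance.

We use three facts from [GMT, Section 6]. They are uniform in $L$ and in small $\lambda$. Symbols refer to the action on $e^{-ikx}$. We keep the phases $e^{\pm i\bar p^\omega x}$ inside the fields.

**(F1) The dressed propagator** [GMT, §6.1, §6.4]. There is a Gevrey-2 symbol $\mu_0=\mu+O(\lambda)$ whose only zeros are simple ones at $\bar p^\omega=p^\omega+O(\lambda)$. Let $K$ be the operator with this symbol. There are Gevrey-2 cutoffs $\chi_{h,\omega}(k)=\bar\chi(2^{-h}(k-\bar p^\omega))$, $h\le0$, with $\chi_{0,+}\chi_{0,-}=0$ and $\chi_{h+1,\omega}=1$ on the support of $\chi_{h,\omega}$. We write
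$$K^{-1}=g^{(0)}+g_++g_-,\qquad g_\omega=\chi_{-1,\omega}/\mu_0 .$$

**(F2) The boundary condition** [GMT, §6.5]. Fix the boundary condition whose momenta are farthest from $\bar p^\pm$. The nearest momenta $k^\pm$ are then at distance of order $1/L$. Let $\langle\cdot\rangle_L$ be the normalized signed expectation of the interacting model with this boundary condition. Then
$$\langle g\rangle_L\to\mathbb E_\lambda g\ \text{ for local }g,\qquad |\langle g\rangle_L|\le C\,\mathbb E_{L,\lambda}|g|\ \text{ for all }g. \tag{3.2}$$
Indeed, that section shows that the partition function of this sector is comparable to the full one. It also shows that the normalized generating function of the sector is the bulk one, up to terms whose coefficients vanish as $L\to\infty$.

**(F3) The bulk flow** [GMT, §6.2–6.4]. For $h\le-1$ with $2^hL\ge C$, there are translation-invariant Gaussian integrations $P_{\le h}$ and $P_h$ for fields $\psi^\pm_{x,\omega}$, diagonal in $\omega$.

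- The covariance of $P_{\le h}$ is $\chi_{h,\omega}/(Z_h\mu_{h,\omega})$, with $|\mu_{h,\omega}(k)|\asymp|k-\bar p^\omega|$. For $h=-1$ it is $g_\omega$.
- The covariance of $P_h$ has Fourier support in that of $\chi_{h,\omega}$, and is bounded by $CZ_h^{-1}2^he^{-c_0\sqrt{2^h|x-y|}}$.
- $Z_{-1}=1$ and $Z_{h-1}/Z_h=1+z_h=1+O(\lambda)$.

Let $\bar D_\omega$ be the linearization of $\mu_0$ at $\bar p^\omega$. For every polynomial $F$,
$$\int P_{\le h}F=\text{const}\int P_{\le h-1}(d\psi)P_h(d\zeta)\big[e^{z_hZ_h\sum_\omega(\psi_\omega^+,\bar D_\omega\psi^-_\omega)}F\big](\psi+\zeta), \tag{3.3}$$
with a constant independent of $F$. Integrating out $g^{(0)}$ and iterating (3.3) produces the effective potentials $V^{(h)}(\sqrt{Z_h}\psi)$ of the dimer model. On fields supported in $\operatorname{supp}\chi_{h+1,\omega}$, they are sums of terms with $n$ fields and $d$ derivatives, at most two per field. The derivatives act after the phases are removed. The kernels have $L^1$ norm per site, with weight $e^{c_0\sqrt{2^h\mathrm{diam}}}$, at most
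$$C^n|C\lambda|^{\max(1,c_0n)}2^{h(2-n/2-d)}. \tag{3.4}$$

## 4. Correlations with local insertions, and proof of Theorems 1–2

Fix a face $\eta_0$ adjacent to the origin. Let $X^0_x$ and $\varpi_x^0$ correspond to $\eta=\eta'=\eta_0$. For local functions $O,O'$, with $O^x$ the translate of $O$, set
$$\Psi_s(O,O';x)=\mathbb E_\lambda\big[O^xO'e^{2\pi isX_x^0}\big].$$
Then $\Psi_s=\varpi^0_x\Psi_{s-1}$. The map $x\mapsto\varpi_x^0$ is a character of $\mathbb Z^2$. By Appendix B and continuity in $\lambda$, $|1-\varpi^0_{(1,0)}|$ is bounded below for small $\lambda$.

**Proposition 1.** *Given $T$, there is a finite set of edges, containing those at the origin, such that the following holds for the algebra $\mathcal O$ of functions of their occupation variables. Consider the relation*
$$\Psi_s(O,O';x)=|\bar\phi(x)|^{-2\nu s^2}\big[c_s(O,O')+O(\|O\|\|O'\||x|^{-\theta})\big], \tag{4.1}$$
*with $c_s$ a bounded bilinear form. All bounds are uniform in small $\lambda$ and in $|\Im s|<T+1$.*

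1. *If $|\Re s|<0.475$, then (4.1) holds for all $O,O'\in\mathcal O$, and $c_s$ has rank one.*
2. *If $0.465<|\Re s|<0.535$, there are $O_s^*,O_s^\sharp\in\mathcal O$ and a linear form $\mathsf y_s$ on $\mathcal O$, all bounded and analytic in $s$, with $\mathsf y_s(O_s^*)=0$ and $\mathsf y_s(O_s^\sharp)=1$. Relation (4.1) holds for $O\in\ker\mathsf y_s$ and all $O'\in\mathcal O$. Moreover $|c_s(O_s^*,O^*_{-s})|\ge1/C$.*

### 4.1. Proof of Theorem 1

We have $\mathbb E_\lambda e^{2\pi isX_x}=\Psi_s(O,O';x)$ with
$$O=e^{2\pi is(\bar h(\eta)-\bar h(\eta_0))},\qquad O'=e^{-2\pi is(\bar h(\eta')-\bar h(\eta_0))}.$$
Part 1 therefore gives (2.2) for $|\Re s|<0.475$. The amplitudes are analytic, being uniform limits of analytic functions.

**The two kernels are transversal.** Let $0.47\le\Re s\le1/2$ and $\epsilon=\mathsf y_{s-1}(O_s^*)$. Apply (4.1) at $s$ to $O_s^*$, and at $s-1$ to $O_s^*-\epsilon O^\sharp_{s-1}$, in both cases with $O'=O^*_{-s}$. Since $\Psi_s=\varpi_x^0\Psi_{s-1}$, we get
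$$c_s(O_s^*,O^*_{-s})=c'\varpi_x^0|\bar\phi(x)|^{-2\nu(1-2s)}+O(|x|^{-\theta})+O(|\epsilon|e^{C|x|}),$$
with $c'$ bounded. Subtract $\varpi^0_{(1,0)}$ times this identity from the same identity at $x+(1,0)$. The terms containing $c'$ cancel up to $O(1/|x|)$, while the left side stays bounded away from zero. Fixing one large $x$ gives $|\epsilon|\ge1/C$. By Cauchy's estimate, such a bound persists for $\Re s<1/2+2\delta$, with $\delta$ independent of $\lambda$.

**The two-term formula.** Write
$$O=\frac{\mathsf y_{s-1}(O)}{\mathsf y_{s-1}(O_s^*)}\,O_s^*+O'',\qquad O''\in\ker\mathsf y_{s-1}.$$
Apply (4.1) at $s$ to the first term and at $s-1$ to the second. This gives
$$\mathbb E_\lambda e^{2\pi isX_x}=\frac{\mathcal C(s)+O(|x|^{-\theta})}{|\bar\phi(x)|^{2\nu s^2}}+\varpi_x\frac{\tilde{\mathcal C}(s)+O(|x|^{-\theta})}{|\bar\phi(x)|^{2\nu(s-1)^2}},$$
with bounded analytic coefficients. The function $\mathcal C$ agrees with the previous one where both are defined. The same argument applies near $\Re s=-1/2$.

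On the line $\Re s=1/2$, compare the formulas at $s$ and at $s-1$, and separate the two oscillations by the subtraction used above. We find $\tilde{\mathcal C}(s)=\mathcal C(s-1)$ there, and hence nearby by analyticity. This proves (2.2), after decreasing $\theta$ so that $\theta\le4\nu\delta$.

**The amplitude does not vanish.** The error in (2.2) is uniform in $\lambda$, and the left side is continuous in $\lambda$ at fixed $x$. Hence $\mathcal C_\lambda(s)\to\mathcal C_0(s)$ as $\lambda\to0$, for small real $s$. By Vitali's theorem the convergence is uniform on $\mathcal D$.

For $\eta=\eta'$, Appendix B shows that $\mathcal C_0$ has no zero in $|\Re s|<1$. So $\mathcal C_\lambda$ has no zero in $\mathcal D$ when $\lambda$ is small. The general case follows from $\mathcal C^{\eta,\eta'}\mathcal C^{\eta',\eta}=\mathcal C^{\eta,\eta}\mathcal C^{\eta',\eta'}$, which holds by the rank-one property and analytic continuation. ∎

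### 4.2. Proof of Theorem 2

If $\eta=\eta'$, then $X_{-x}$ has the law of $-X_x$, so $\mathcal C$ is even. Complex conjugation then shows that it is real on the real axis. It is positive there because $\mathcal C(0)=1$ and it has no zeros. For $x_1+x_2$ even we have $\varpi_x=e^{-2\pi i\rho\cdot x}$, and (2.2) at $s=1/2$ is (2.3).

For part 2, take the logarithm of (2.2) on a small disc and apply Cauchy's estimate.

For part 3, write $\mathbb P_\lambda(X_x=y)=\int_{-1/2}^{1/2}\mathbb E_\lambda e^{2\pi is(X_x-y)}ds$. The integrand is entire and periodic, so we may shift to $s=s_0+t$ with $s_0=-iy/(2\pi v)$. The term $k=0$ of (2.2) becomes $e^{-y^2/2v}\,\mathcal C(s_0+t)e^{-2\pi^2vt^2}$, and Laplace's method gives the claim. The integral of the other terms is smaller by a power of $|x|$. ∎

## 5. Renormalization Group analysis

### 5.1. Preliminaries

All charges in this section satisfy $|\Re s|<0.54$ and $|\Im s|<T+2$. We choose parameters in the following order:

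- a large power of two, $\gamma$, and we put $\ell_j=\gamma^j$;
- a large core radius $\ell_*=\ell_{j_*}$, and we put $\varepsilon=\ell_*^{-1/8}$ and $\bar\ell_j=\max(\ell_j,\ell_*)$;
- small numbers $r_*$ and $\lambda_0$.

Constants $C$ depend only on the model and on $T$. Constants $C_\gamma$ may also depend on $\gamma$, and constants $C_*$ on all these parameters. A quantity is $o(1)$ if it tends to zero as $r_*,\lambda,1/L\to0$ with $\gamma,\ell_*$ fixed. All bounds are uniform in $j$, in $L$ and in the positions of the vortices.

**Potentials.** The field $\psi^\pm_{x,\omega}$ has *type* $(\pm,\omega)$ and *chiral charge* $\pm\omega$. We write it as $\psi_f$, with position $x_f$ and charge $q_f$. A *potential* is a polynomial $V=\sum_{\mathbf f}V(\mathbf f)\psi_{f_1}\cdots\psi_{f_n}$ with antisymmetric kernels, no constant term, and equally many $\psi^+$ and $\psi^-$ in each monomial. It is *neutral* if every monomial has total chiral charge zero. For a weight $w>0$, let
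$$\|V\|_{j,w}=\sup_x\frac{\varepsilon\ell_j^2}{w(x)}\sum_n\sum_{\mathbf f:\,x_{f_1}=x}|V(\mathbf f)|\,(\varepsilon\ell_j)^{-n/2}e^{(\operatorname{diam}\mathbf f/\ell_j)^{1/4}},\qquad\|V\|_j=\|V\|_{j,1}.$$
The weaker norm $\|\cdot\|^-_{j,w}$ has an extra factor $2^{-n}$ and half the exponent in the exponential.

The *chiral rotation* $\mathcal G_\varphi$ is the substitution $\psi_f\mapsto e^{q_f\varphi(x_f)}\psi_f$. We write $\varphi(\mathbf f)=\sum_iq_{f_i}\varphi(x_{f_i})$. For a function $B$, the potential $B\star V$ has kernel $V(\mathbf f)\frac1n\sum_iB(x_{f_i})$.

**One RG step.** Put $h_j=-1-j\log_2\gamma$, and normalize the field on scale $h_j$ by $\sqrt{Z_{h_j}}$. Composing (3.3) from $h_j$ to $h_{j+1}$ replaces an integrand $F$, up to a constant factor, by
$$\mathcal T_jF=\mathcal S_j^0\int P_{\Gamma_j}(d\zeta)\,e^{Q_j(\psi,\zeta)}F(\psi+\zeta).$$
Here $\zeta$ has one component for each intermediate scale, and $\psi+\zeta$ includes their sum. The covariance satisfies
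$$|\Gamma_j(x,y)|\le C_\gamma\ell_j^{-1}e^{-\sqrt{|x-y|/\ell_j}/C_\gamma}. \tag{5.1}$$
The neutral quadratic form $Q_j$ collects the exponents in (3.3), with $\bar D_\omega$ replaced by $\chi_{h+1,\omega}\bar D_\omega$. Its norm is $o(1)$. The substitution $\mathcal S_j^0$ multiplies the Fourier modes of $\psi_\omega$ by $\kappa_j\chi_{h_{j+1}+1,\omega}$, where $\kappa_j=(Z_{h_j}/Z_{h_{j+1}})^{1/2}=1+o(1)$. The inserted cutoffs equal $1$ on the supports of the fields, so they do not change any integral.

Write $\mathcal T_je^V=e^{E_j(V)+\mathcal R_j(V)}$, with $E_j$ a number and $\mathcal R_j$ a potential. Both maps commute with translations and with constant chiral rotations. The bulk potentials are $V_0=V^{(-1)}$ and $V_{j+1}=\mathcal R_j(V_j)$. For $j\ge1$, $V_j$ is $V^{(h_j)}$ evaluated on smoothed fields. So (3.4) gives $\|V_j\|_j=o(1)$, also with any fixed power of $\operatorname{diam}/\ell_j$ inserted.

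We stop at the last $j=j_L$ with $\ell_j\le L/C$, for a large $C$, and integrate all remaining fields at once. By (F2), their covariance also obeys (5.1).

**Vortex profiles.** Define the real matrix $\mathsf M_0$ by $D_\omega(\mathsf M_0B)=-i\omega D_\omega(B)$. It satisfies $\mathsf M_0^2=-1$. Let $\mathsf M$ be a nearby complex matrix, to be fixed in §5.5. Define a symmetric matrix $S$ by $B\cdot SB=\det(B,\mathsf MB)$. It is close to a definite real matrix. Let $\mathsf Q(x)=\pm x\cdot S^{-1}x$, with the sign making $\Re\mathsf Q>0$, and set
$$\Phi=\tfrac\varkappa2\log\mathsf Q .$$
The curl of $\mathsf M\nabla\Phi$ is $\sum S_{kl}\partial_k\partial_l\Phi$, which vanishes away from $0$. For $\mathsf M=\mathsf M_0$ and $\varkappa=\pm1$, this field is the gradient of a polar angle in suitable linear coordinates. We can therefore choose $\varkappa$ near $1$ or $-1$ so that the circulation around $0$ is $2\pi$. The orientation is the one giving the plus sign in (5.19).

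Fix a smooth $\mathsf h$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Let
$$\Phi_j=\varkappa\log\bar\ell_j+(\Phi-\varkappa\log\bar\ell_j)\,\mathsf h(|x|/\bar\ell_j).$$
To define $\Phi_j$ on the torus, interpolate in the same way to the constant $\varkappa\log L$ between $|x|=L/8$ and $L/4$.

We place vortices of charges $s_c$ at $c\in\{a,b\}$, with $R=|a-b|\ge\ell_*$, or a single vortex. Set
$$\varphi_j=\sum_cs_c\Phi_j(\cdot-c),\quad\sigma_c=|\Re(\varkappa s_c)|,\quad w_{c,j}(x)=\frac{\ell_j}{\bar\ell_j+|x-c|},\quad u_c(x)=\frac{\bar\ell_{j+1}+|x-c|}{\bar\ell_j+|x-c|}.$$
Thus $w_{c,j}=\gamma^{-1}u_cw_{c,j+1}$. In a norm on scale $j$, $w_c$ means $w_{c,j}$. For a vortex at $0$,
$$\ell_j^k|\nabla^k\Phi_j|\le Cw^k\ \ (k=1,2),\qquad|\Phi_{j+1}-\Phi_j|\le C_\gamma w^2,\qquad\Phi_{j+1}-\Phi_j=\varkappa\log u+O(1). \tag{5.2}$$

Call $\varphi$ *tame on scale $j$* if $|\varphi(x)-\varphi(y)|\le C_1\log(2+|x-y|/\ell_j)$. We fix $C_1$ so that every $\varphi_j$ is tame on scale $j$. A pair $(\varphi,\varphi')$ is *admissible at step $j$* in either of two cases:

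- $\varphi=\varphi'$ is tame on scale $j+1$;
- $(\varphi,\varphi')=(\varphi_j,\varphi_{j+1})$, and there is one vortex, or $R\ge\ell_{j+1}$, or $s_a=-s_b$.

For such a pair, let $\mathcal S_j=\mathcal G_{-\varphi'}\mathcal S_j^0\mathcal G_\varphi$.

### 5.2. Dimensional bounds

A type of charge $q$ is *bad for $c$* if $q\,\Re(\varkappa s_c)<0$. At most two of the four types are bad for a given vortex.

**Lemma 1.** *Let $V$ have degree $n$, with at most $n_c\le2$ distinct types bad for $c$ in each monomial. Let $w=\prod_cw_c^{\beta_c}$, with $\beta_c\ge0$ and $\beta=\sum_c\beta_c\le3$. If there is one vortex, or if $R\ge\ell_{j+1}$, then*
$$\|\mathcal S_jV\|_{j+1,w}\le C^n\gamma^{2-n/2-\beta}\Big[\log\gamma\,\max_c\gamma^{(\beta_c+n_c\sigma_c-2)_+}\Big]\|V\|^-_{j,w}. \tag{5.3}$$
*The bracket can be omitted if $j<j_*$, or if $\varphi=\varphi'$ and $w=1$. If $s_a=-s_b$ and $R\le\ell_j$, then (5.3) holds for $w=w_b^\beta$ with $\sigma_c$ replaced by $0$. For every admissible pair the norm is at most $C_\gamma$, uniformly in $n$.*

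*Suppose that $\varphi=\varphi'=0$ and that $V$ is translation invariant. Then $\mathcal S_j^0$ annihilates the non-neutral quadratic terms. It gains an extra factor $C\gamma^{-1}$ on non-neutral quartic terms, and on neutral quadratic terms whose symbols vanish at $k^\omega$.*

*Proof.* Write $\ell'=\ell_{j+1}$. Call a linear form in the fields *regular at $x$* if its coefficients are bounded by $C\ell'^{-2}e^{-\sqrt{|x-y|/\ell'}/C}$. By Gevrey decay and the tameness of $\varphi'$, $\mathcal S_j\psi_f$ is $e^{q_f(\varphi-\varphi')(x_f)}$ times a form regular at $x_f$. Also, for $|x-x'|\le\ell'$, smoothing the difference
$$\psi^\pm_{x,\omega}-e^{\pm ik^\omega(x-x')}\psi^\pm_{x',\omega} \tag{5.4}$$
gains a factor $|x-x'|/\ell'$.

By (5.2), the prefactor is bounded unless $j\ge j_*$ and $f$ is bad for a vortex $c$ within distance $\ell'$. In that case it is at most $Cu_c(x_f)^{\sigma_c}$ for one such $c$. Use (5.4) to move the smoothed field to $c$. This writes $\mathcal S_j\psi_f$ as a regular form, plus $O(u_c(x_f)^{\sigma_c})$ times a regular form that depends only on $c$ and on the type. Here we used $u_c(x_f)^{\sigma_c}|x_f-c|/\ell'\le C$.

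By anticommutation, each of the latter forms occurs at most once in a product. Let $x=x_{f_1}$ and $D=\operatorname{diam}\mathbf f/\ell_j$, and note that $u_c(x_f)\le(1+D)u_c(x)$. Expanding the product gives, for large $\gamma$,
$$\sum_{\mathbf g:\,x_{g_1}=x'}|(\mathcal S_j\psi_{\mathbf f})(\mathbf g)|\,e^{2(\operatorname{diam}(\mathbf f\cup\mathbf g)/\ell')^{1/4}}\le\frac{C^ne^{D^{1/4}/4}}{\ell'^2(1+|x-x'|/\ell')^{20}}\prod_cu_c(x)^{n_c\sigma_c}. \tag{5.5}$$

The change of normalization in the norm gives $\gamma^{2-n/2}$, and the change of weight gives $\gamma^{-\beta}\prod u_c^{\beta_c}$. The average of $u_c^p$ over a ball of radius $\ell'$ is at most $C\gamma^{(p-2)_+}\log\gamma$. If $R\ge\ell'$, one of $u_a,u_b$ is bounded at each point. This proves (5.3). For $j<j_*$ we have $u_c=1$, and in all cases $u_c\le\gamma$. For opposite charges with $R\le\ell_j$, the function $\varphi_j-\varphi_{j+1}$ is bounded.

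For the last assertions, a translation-invariant quadratic term pairs equal momenta, and the two cutoffs have disjoint supports. A non-neutral quartic monomial has two fields of the same type, so one of them can be replaced by (5.4). The same replacement is possible in a neutral quadratic term whose symbol vanishes at $k^\omega$. The gain is $\min(1,D/\gamma)$, and the unused exponential decay absorbs $D$. ∎

The next lemma is a form of the standard fermionic cluster expansion. It is proved in Appendix A.

**Lemma 2.** *Let $(\varphi,\varphi')$ be admissible. Let $N$ be neutral and translation invariant, and suppose $\|\mathcal G_{-\varphi}N\|_j,\|U\|_j\le\varepsilon$. Then*
$$\mathcal G_{-\varphi'}\big[\mathcal R_j(N+\mathcal G_\varphi U)-\mathcal R_j(N)\big](\mathbf g)=\sum_{k\ge1}\sum_{\mathbf f^1,\dots,\mathbf f^k}\mathsf k(\mathbf g;\mathbf f^1,\dots,\mathbf f^k)\,e^\Theta\prod_{i=1}^kU(\mathbf f^i), \tag{5.6}$$
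*where $\Theta=\sum_i\varphi(\mathbf f^i)-\varphi'(\mathbf g)$. The kernel $\mathsf k$ is translation invariant and independent of $\varphi,\varphi'$. It vanishes unless inputs and output have the same total charge.*

*Let $\Xi$ be the number of fields in $\mathbf g,\mathbf f^1,\dots,\mathbf f^k$ plus their joint diameter divided by $\ell_j$. For each fixed $p$, the $k$-linear map with kernel $|\mathsf ke^\Theta|\Xi^p$ has norm at most $C_\gamma^k$ from $\|\cdot\|_j$ to $\|\cdot\|_{j+1}$. The term $k=1$ is $\mathcal S_jU$ plus a term for which this bound is $C_\gamma\varepsilon$.*

*Likewise, $E_j(N+\mathcal G_\varphi U)-E_j(N)=\ell_j^{-2}\sum_xe_j(x)$. The density $e_j(x)$ has the expansion (5.6), with $\mathbf g$ empty and the first field of $\mathbf f^1$ at $x$, and with bounds $\varepsilon^{-1}C_\gamma^k$.*

We will repeatedly use two consequences. First, $w_c(y)\le\Xi w_c(x)$ for any two points of a term. Hence the weights of the inputs multiply to give a weight for the output.

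Second, take the pair $(\varphi_j,\varphi_{j+1})$, and let $\Theta^c$ and $\varphi_j^c$ be the parts due to vortex $c$. Charge conservation and (5.2) give, at any point $x$ of the term,
$$|\Theta^c|\le C_\gamma\Xi^3w_c(x),\qquad|\Theta^c-\ell_j\nabla\varphi^c_j(x)\cdot\mathsf d|\le C_\gamma\Xi^5w_c(x)^2. \tag{5.7}$$
Here $\ell_j\mathsf d=\sum_{\rm in}q_f(x_f-x)-\sum_{\rm out}q_g(x_g-x)$, with shortest displacements on the torus.

### 5.3. The neutral part of the bulk potential

Let $\Pi$ be the projection onto neutral terms of degree at most four. Define
$$N_0=0,\qquad N_{j+1}=\Pi V_{j+1}+(1-\Pi)\mathcal R_j(N_j),\qquad U_j^0=V_j-N_j .$$
Each $N_j$ is neutral and translation invariant.

**Lemma 3.** *We have $\|\mathcal G_\varphi N_j\|_j=o(1)$ for all $\varphi$ tame on scale $j$, and $\|U_j^0\|_j=o(1)\,\ell_j^{-1/2}$.*

*Proof.* On the range of $\Pi$, a tame rotation costs a fixed power of the diameter. Thus $\mathcal G_\varphi\Pi V_{j+1}$ is $o(1)$.

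The rest of $N_{j+1}$ has degree at least six, and $\mathcal R_j(0)$ is quadratic. A function tame on scale $j+1$ is tame on scale $j$. Lemmas 1 and 2, applied with background $N=0$, therefore give
$$\|\mathcal G_\varphi N_{j+1}\|_{j+1}\le o(1)+(C\gamma^{-1}+C_\gamma\varepsilon)\|\mathcal G_\varphi N_j\|_j .$$
This proves the first claim.

Next, $U^0_{j+1}=(1-\Pi)[\mathcal R_j(N_j+U_j^0)-\mathcal R_j(N_j)]$. For $j\ge1$ we have $\Pi U^0_j=0$, so the last part of Lemma 1 gives the same contraction factor. This factor is less than $\gamma^{-1/2}$. ∎

We represent the potential in the presence of vortices as $N_j+\mathcal G_{\varphi_j}U_j$. Then
$$U_{j+1}=\mathcal G_{-\varphi_{j+1}}\big[\mathcal R_j(N_j+\mathcal G_{\varphi_j}U_j)-N_{j+1}\big]. \tag{5.8}$$
This is (5.6) with one more term, $k=0$, whose kernel is $\Pi[\mathcal R_j(N_j)-\mathcal R_j(V_j)]$. That kernel is neutral of degree at most four, so $|e^\Theta|\le\Xi^C$ on it. By Lemmas 2 and 3, this term is $o(1)\ell_j^{-1/2}$, also with a factor $\Xi^p$. Without vortices, the solution of (5.8) is $U_j^0$.

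### 5.4. The chiral rotation and the first integration

Let $\mathcal O$ be the algebra of functions $\xi=\sum_P\xi_P1_P$ of the edges whose black endpoint is within $2\ell_*$ of the origin. Call $\xi$ *small* if
$$|\xi_\emptyset|<1,\qquad|\xi_{\{e\}}|<\ell_*^{-4/3},\qquad|\xi_P|<r_*\ \text{ for }|P|\ge2 .$$
For $e=(x,x+v_r)$, let $\mathsf a_e$ be the line integral of $\mathsf M\nabla\Phi_0$ from $x$ to $x+v_r$. Let $\bar1_e=1_e-\mathbb E_\lambda1_e$. Each vortex carries a charge $s_c$ and a small insertion $\xi_c$, and we study
$$e^F=\Big\langle\exp\sum_c\Big[is_c\sum_e\mathsf a_{e-c}\bar1_e+(\xi_c)^c\Big]\Big\rangle_L . \tag{5.9}$$
A superscript $a$ or $b$ on $U_j$ or $F$ means that only that vortex is present.

**Lemma 4.** *The quantity (5.9) is computed by the flow (5.8) from an initial potential $U_0$. As long as the flow satisfies $\|U_j\|_j\le\varepsilon$,*
$$F=\text{an affine function of }(s_c,\xi_{c,\emptyset})_c+\sum_{j=-1}^{j_L}\ell_j^{-2}\sum_xe_j(x),$$
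*where scale $-1$ has the length and weights of scale $0$. Moreover:*

1. *For one vortex, $U_0=U_0^0+\nabla\varphi_0\star J_0+W_0$, with $\|W_0\|_{0,w^2}\le C(1+\ell_*^2\max_e|\xi_{\{e\}}|)$. Here $J_0=(J_0^1,J_0^2)$ is translation invariant and has norm at most $C$, and $J_0^l$ is affine in the $l$-th column of $\mathsf M$.*
2. *The $\psi^+_\omega\psi^-_\omega$ part of $B\cdot J_0$ has symbol $D_\omega((\mathsf M-\mathsf M_0)B)+o(1)|B|$ at $k^\omega$.*
3. *For two vortices, $\|U_0-U_0^a-U_0^b+U_0^0\|_{0,w_aw_b}\le C$.*
4. *Take $k_c$ derivatives in $s_c$ and $l_c$ in $\xi_c$, of total order between one and four. These derivatives of $U_0$ and $e_{-1}$ are bounded by $C_*$ with the weight $\prod_cw_c^{k_c+3l_c}$.*

*Proof.* Write $\varphi=\varphi_0$ and $B^{[\omega]}=e^{-\omega\varphi}Be^{\omega\varphi}$. A tilde on an operator with index $\omega$ denotes this conjugation. We shall replace the covariance $K^{-1}$ by
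$$\mathsf C=g^{(0)}+\tilde g_++\tilde g_- .$$

*The inverse of $\mathsf C$ is local.* Call an operator *local* if the submultiplicative norm $\sum_z\sup_x|B(x,x+z)|e^{|z|^{1/3}}$ is at most $C$. If $B$ has a Gevrey-2 symbol, then $B$ is local and $B^{[\omega]}-B$ has norm $O(1/\ell_*)$.

Put $\chi_\omega=\chi_{0,\omega}$ and $\chi'_\omega=Kg_\omega$. Since $\chi_+\chi_-=0$, the operator
$$\mathsf P_\omega=(1-\tilde\chi_\omega\tilde\chi_{-\omega})^{-1}\tilde\chi_\omega(1-\tilde\chi_{-\omega})$$
is local. Since $\tilde\chi_\omega\tilde g_\omega=\tilde g_\omega$, it satisfies $\mathsf P_\omega\tilde g_{\omega'}=\delta_{\omega\omega'}\tilde g_\omega$. Set
$$\Delta=\sum_\omega(K^{[\omega]}-K)\mathsf P_\omega,\qquad I=1+\Delta g^{(0)}+\sum_\omega(\tilde\chi'_\omega-\chi'_\omega).$$
Then $(K+\Delta)\tilde g_\omega=\tilde\chi'_\omega$ and $(K+\Delta)\mathsf C=I$. Hence $\tilde K=\mathsf C^{-1}=I^{-1}(K+\Delta)$ is local. So are
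$$\tilde K\tilde g_\omega=I^{-1}\tilde\chi'_\omega,\qquad\tilde g_\omega\tilde K=\mathsf P_\omega(1-g^{(0)}\tilde K),\qquad\tilde g_\omega\tilde K\tilde g_\omega-\tilde g_\omega=-\mathsf P_\omega g^{(0)}\tilde K\tilde g_\omega. \tag{5.10}$$
All these operators are convergent power series in differences $B^{[\pm]}-B$, with local translation-invariant coefficients.

*The Jacobian is local.* Replace $\varphi$ by $t\varphi$ in the conjugations. Then $\partial_t\log\det\mathsf C=\sum_\omega\omega\operatorname{tr}\tilde K[\tilde g_\omega,\varphi]$. Insert the conjugate of the identity
$$[g,\varphi]=-g[K,\varphi]g+g[\chi',\varphi]+[\chi',\varphi]g+[g(1-\chi'),\varphi],$$
where $g=g_\omega$ and $\chi'=\chi'_\omega$. The symbol of $g(1-\chi')$ is Gevrey. Also,
$$\operatorname{tr}\tilde g_\omega[K^{[\omega]},\varphi]=\operatorname{tr}g_\omega[K,\varphi]=0 .$$
By (5.10), $\log\det(K\mathsf C)$ is therefore an integral of traces of local operators. Their kernels depend on $\varphi$ only through differences $\varphi(x)-\varphi(y)$.

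*The initial potential.* Apply (3.1) to (5.9), and take $-(\psi^+,\tilde K\psi^-)$ as the Gaussian part of the action. The interaction is
$$\mathsf V=(\psi^+,\tilde K\psi^-)-\sum_eE_e+V .$$
Its norm is $O(1/\ell_*)+o(1)$, even with an extra factor $4^n$ and four times the exponent. Its non-quadratic part is $o(1)$. Let $U_0$ be the non-constant part of
$$\log\int P_{g^{(0)}}(d\zeta)\,e^{\mathsf V(\zeta+\psi_++\psi_-)} .$$
The constant part and the Jacobian define $e_{-1}$. The remaining fields have covariances $\tilde g_\omega$, so the remaining integral is $\int P_{\le-1}e^{\mathcal G_{\varphi_0}U_0}$, as claimed.

Appendix A applies to this first integration with constants $C$. Together with the series above, it expresses $U_0$ and $e_{-1}$ as sums of terms that converge absolutely with any fixed power of their size. Each term depends on the vortices through differences of $\varphi$, through the $s_c\mathsf a_{e-c}$, and through the coefficients of $\xi_c$.

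Up to a power of the size, each variable of the first two kinds is $O(w_c(x))$, and is linear in $\nabla\varphi^c(x)$ with an error $O(w_c(x)^2)$. Those of the third kind are located where $w_c\asymp1/\ell_*$. Termwise Taylor expansion and differentiation give parts 1, 3 and 4.

For part 2 we may take $\lambda=0$ and a constant gradient $B$. The symbol of $K^{[\omega]}$ is $\mu(k+i\omega B)$. So the first-order symbol of $\tilde K-K$ at $p^\omega$ is $i\omega D_\omega(B)=-D_\omega(\mathsf M_0B)$. The vector potential contributes
$$-i\sum_r(v_r\cdot\mathsf MB)K_re^{-ip^\omega\cdot v_r}=D_\omega(\mathsf MB).\qquad∎$$

### 5.5. Fixing the counterterms

We use the following fixed point argument twice.

**Lemma 5.** *Consider a recursion $W_{j+1}=S_jW_j+\mathcal E_j(W_j)$, $0\le j<n$, in finite-dimensional normed spaces. Assume that $S_j=S'_j+\mathsf m_jy_j$ and $y_{j+1}S_j=\Lambda_jy_j$, where $y_j$ is linear with values in $\mathbb C^d$ and $\Lambda_j\in\mathbb C\setminus\{0\}$. Given $\tau_j>0$, put*
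$$\Sigma_j=\sum_{i=j}^{n-1}|\Lambda_j\cdots\Lambda_i|^{-1}\|y_{i+1}\|\tau_{i+1}.$$
*Suppose that, for some $\delta_1\le1/4$:*

- *$\|S'_j\|\le\tau_{j+1}/4\tau_j$ and $\delta_1\|\mathsf m_j\|\Sigma_j\le\tau_{j+1}/4$;*
- *on the ball of radius $\tau_j$, $\mathcal E_j$ is bounded by $\delta_1\tau_{j+1}$ and has Lipschitz constant at most $\delta_1\tau_{j+1}/\tau_j$;*
- *there are initial data $\iota(z)$, $|z|\le\delta_1\Sigma_0$, with $y_0\iota(z)=z$, $\|\iota(0)\|\le\tau_0/4$, and Lipschitz constant at most $\tau_0/(4\delta_1\Sigma_0)$.*

*Then the orbit of some $\iota(z)$ satisfies $\|W_j\|\le\tau_j$ for all $j$. This $z$ depends analytically on analytic parameters.*

*Proof.* Given a sequence with $\|W_j\|\le\tau_j$, set
$$z_j=-\sum_{i\ge j}(\Lambda_j\cdots\Lambda_i)^{-1}y_{i+1}\mathcal E_i(W_i),\qquad W_0'=\iota(z_0),\qquad W'_{j+1}=S_j'W_j+\mathsf m_jz_j+\mathcal E_j(W_j).$$
This map preserves the bounds and contracts the norm $\max_j\|W_j\|/\tau_j$ by $3/4$. We have $z_{j+1}=\Lambda_jz_j+y_{j+1}\mathcal E_j(W_j)$. At the fixed point, induction gives $y_jW_j=z_j$, so the fixed point is an orbit. ∎

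#### 5.5.1. The matrix $\mathsf M$

Let $\mathcal L_j$ be the linearization of (5.8) at $U_j^0$, without vortices. Let $H_j$ be the sum of the series for (5.8) at $U=U_j^0$, with $e^\Theta$ replaced by $\mathsf d$ and with the base point averaged over the output fields. Then $\|H_j\|_{j+1}=o(1)\ell_j^{-1/2}$. Define translation-invariant potentials by
$$J_{j+1}=\gamma^{-1}(\mathcal L_jJ_j+H_j). \tag{5.11}$$
The matrix $\mathsf M$ enters only through $J_0$.

Apply Lemma 5 to each of the two components, with $S_j=\gamma^{-1}\mathcal S_j^0$ and $\tau_j=C\ell_j^{-1/2}$. Let $y_j\in\mathbb C^2$ be $\ell_j$ times the symbols of the $\psi^+_\omega\psi_\omega^-$ parts at $k^\omega$. Let
$$\mathsf m_jz=S_j\Big(\ell_j^{-1}\sum_{x,\omega}z_\omega\psi^+_{x,\omega}\psi^-_{x,\omega}\Big).$$
Then $\Lambda_j=\kappa_j^2$, the norms of $y_j$ and $\mathsf m_j$ are at most $C$, and $\Sigma_j\le C\tau_j$. Lemma 1 gives $\|S_j'\|\le C/\gamma$, and Lemma 2 allows $\delta_1=C_\gamma\varepsilon$. Since $D_+$ and $D_-$ are independent on $\mathbb C^2$, Lemma 4(2) provides $\iota$.

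We obtain $\mathsf M=\mathsf M_0+O(C_\gamma\varepsilon)$, independent of the charges, such that
$$\|J_j\|_j\le C\ell_j^{-1/2}.$$
By Lemma 2, the same bound holds with $C_\gamma$ when a fixed power of the size is inserted. We fix this $\mathsf M$, and take $\ell_*$ so large that $\big|\sigma_c-|\Re s_c|\big|\le0.005$.

#### 5.5.2. The remainder

Define $W_j$ by
$$U_j=U_j^0+\ell_j\nabla\varphi_j\star J_j+W_j, \tag{5.12}$$
and put $w=\sum_cw_c$. As long as $\|U_j\|_j\le\varepsilon$, equation (5.8) becomes
$$W_{j+1}=\mathcal S_jW_j+\mathcal E_j(W_j),\qquad\|\mathcal E_j(0)\|_{j+1,w^2}\le C_\gamma\ell_j^{-1/2},\qquad\operatorname{Lip}\mathcal E_j\le C_\gamma\varepsilon, \tag{5.13}$$
in the norms with weight $w^2$.

The Lipschitz bound is Lemma 2. For the bound at $W_j=0$, insert (5.12) in the series and use (5.7) together with
$$|e^\Theta-1-\Theta|\le|\Theta|^2\max(1,|e^\Theta|).$$
Lemma 2 applies both with and without the factor $e^\Theta$. Moving $\ell_j\nabla\varphi_j$ from an input to the output costs $O(w^2)$.

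The terms of order zero sum to $U^0_{j+1}$. By (5.11), those of order one sum to $\ell_{j+1}\nabla\varphi_j\star J_{j+1}$, and $\ell_{j+1}\nabla(\varphi_j-\varphi_{j+1})=O(C_\gamma w^2)$. Every remaining term carries the weight $w^2$. It also contains a factor $U_j^0$, a factor $J_j$, or the kernel $k=0$, each of which is $O(C_\gamma\ell_j^{-1/2})$. This proves (5.13).

We will bound $\|W_j\|_{j,w^2}$ by
$$\tau_j=\ell_*^{-1/4}\begin{cases}(\ell_*/\ell_j)^{15/16},&j\le j_*,\\(\ell_*/\ell_j)^{\vartheta},&j\ge j_*,\end{cases}$$
with $\vartheta=1/50$ or $1/4$. Note that $\ell_j^{-1/2}\le\ell_*^{-1/4}\tau_j$ and $\tau_j\sup w\le2\ell_*^{-1/4}$. Consequently, a bound $\|W_j\|_{j,w^2}\le C_\gamma\tau_j$ ensures $\|U_j\|_j<\varepsilon$. Also, $\mathcal E_j$ meets the hypothesis of Lemma 5 with $\delta_1=C_\gamma\varepsilon$.

#### 5.5.3. One vortex with $|\Re s|<0.48$

Take $\vartheta=1/50$ and any small $\xi$. Lemma 4 gives $\|W_0\|_{0,w^2}\le C\ell_*^{2/3}\le\tau_0=\ell_*^{11/16}$.

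By Lemma 1, the norm of $\mathcal S_j$ is at most $C/\gamma$ for $j<j_*$, and at most $C\gamma^{2\sigma-1}\log\gamma$ afterwards. Since $\sigma\le0.485$, both are less than $\tau_{j+1}/4\tau_j$. Hence $\|W_j\|_{j,w^2}\le\tau_j$ for all $j$. We call these pairs $(s,\xi)$ *good of the first kind*.

#### 5.5.4. One vortex with $0.46<|\Re s|<0.54$

Take $\vartheta=1/4$, and put the vortex at $0$. Now $0.45\le\sigma\le0.55$. The bad types are $\psi^+_\omega$ and $\psi^-_{-\omega}$, where $\omega=-\operatorname{sign}\Re(\varkappa s)$.

By (5.3), $\mathcal S_j$ has norm at most $C\gamma^{-0.45}\log\gamma$ on all terms except $\sum W(x,x')\psi^+_{x,\omega}\psi^-_{x',-\omega}$. For that term, define
$$y_j(W)=\ell_j^{-1}\sum_{x,x'}W(x,x')\,e^{\omega(\varphi_j(x)+\varphi_j(x')-2\varphi_j(0))}\,e^{ik^\omega x-ik^{-\omega}x'} .$$
The first exponential decays like $(1+|x|/\bar\ell_j)^{-2\sigma}$, up to a power of $1+|x-x'|/\ell_j$. Thus $\|y_j\|\le C$.

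Up to normalization, $y_j$ evaluates $\mathcal G_{\varphi_j}W$ on two plane waves on which the cutoffs equal $1$. Hence $y_{j+1}\mathcal S_j=\Lambda_jy_j$ exactly, with
$$|\Lambda_j|=\kappa_j^2\gamma^{-1}(\bar\ell_{j+1}/\bar\ell_j)^{2\sigma}.$$
It follows that $\Sigma_j\le C\tau_j$ for $j\ge j_*$, and that $\Sigma_0\le C\ell_*^{3/4}$.

Put $\mathsf m_j=0$ for $j<j_*$, where $\|\mathcal S_j\|\le C/\gamma$. For $j\ge j_*$, put $\mathsf m_j=\mathcal S_j(\ell_j\psi^+_{0,\omega}\psi^-_{0,-\omega})$, whose norm is at most $C\gamma^{2\sigma-1}$ by (5.5). We estimate $S'_j=\mathcal S_j-\mathsf m_jy_j$ on the exceptional term in two regions.

- If $|x|\le\ell_{j+1}$, the subtraction produces differences (5.4). These replace $u^{2\sigma}$ by $u^{2\sigma-1}$ in (5.5). The resulting norm is at most $C\gamma^{-0.9}\log\gamma$.
- If $|x|>\ell_{j+1}$, then $u$ is bounded, so $\mathcal S_j$ contributes $C/\gamma$. The contribution to $y_j$ is at most $C\gamma^{-2\sigma}$, so $\mathsf m_jy_j$ also contributes $C/\gamma$.

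Thus $\|S'_j\|\le\tau_{j+1}/4\tau_j$.

For the initial data, let $e(x)$ be the edge of type $1$ at $x$, and put
$$\xi^\sharp=\ell_*^{-2}\sum_{|x|\le\ell_*/2}e^{-i(p^\omega-p^{-\omega})x}\,1_{e(x)} .$$
Fix a complement of $\xi^\sharp$ in $\mathcal O$ that contains the constants. Take $\xi=\xi'+m\xi^\sharp$, where $\xi'$ lies in the complement and has all coefficients smaller than $r_*$. For $|m|\le\ell_*^{2/3}/2$ this $\xi$ is small. The expansion of Lemma 4 gives
$$\partial_mW_0=-t_1\ell_*^{-2}\sum_{|x|\le\ell_*/2}e^{-i(p^\omega-p^{-\omega})x}\psi_x^+\psi_x^-+O(1/\ell_*)+o(1)$$
in the norm $\|\cdot\|_{0,w^2}$, where $\psi=\psi_++\psi_-$.

Since $\varphi_0$ is constant on this disc, $\partial_my_0(W_0)$ is close to $-\pi t_1/4$. At $m=0$ we have $\|W_0\|_{0,w^2}\le C$. We may therefore use $z=y_0(W_0)$ as the parameter, with Lipschitz constant $C$. The last hypothesis of Lemma 5 holds because
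$$\delta_1\Sigma_0\le C_\gamma\ell_*^{5/8}\ll\ell_*^{2/3}\ll\tau_0 .$$

We obtain an analytic function $m(s,\xi')$, independent of $\xi'_\emptyset$, for which $\|W_j\|_{j,w^2}\le\tau_j$ for all $j$. We call the pairs $(s,\xi'+m(s,\xi')\xi^\sharp)$ *good of the second kind*. Those with $|\Re s|<0.48$ are also of the first kind. Every good pair can therefore be joined to $(0,0)$ by a path of good pairs of length at most $C_*$.

### 5.6. The flow with two vortices

**Lemma 6.** *Let both pairs $(s_c,\xi_c)$ be good. Take $\vartheta=1/4$ if both are of the second kind, and $\vartheta=1/50$ otherwise. Then $\|W_j\|_{j,w^2}\le C_\gamma\tau_j$ as long as $\ell_j\le R$, and for all $j$ if $s_a=-s_b$. In particular $\|U_j\|_j\le C_*\ell_j^{-\vartheta}$ on these scales.*

*Proof.* Let $Y_j=U_j-U_j^a-U_j^b+U_j^0$. The one-vortex bounds give
$$\|U_j^c-U_j^0\|_{j,w_c}\le C_\gamma\min(1,\tau_j).$$
Suppose $\ell_{j+1}\le R$. If $Y_j$ were zero, each term of $Y_{j+1}$ would be $\mathsf k$ times
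$$\int_0^1\!\!\int_0^1\partial_t\partial_{t'}\Big[e^{t\Theta^a+t'\Theta^b}\prod_i\big(U_j^0+t(U_j^a-U_j^0)+t'(U_j^b-U_j^0)\big)(\mathbf f^i)\Big]dt\,dt' .$$
The modulus of the exponential is largest at a corner of the square, and every corner is admissible. By (5.7) and Lemma 2, the sum has norm at most $C_\gamma\tau_j$ with weight $w_aw_b$.

With this weight, (5.3) bounds $\mathcal S_j$ by $C/\gamma$ for $j<j_*$, and by $C\gamma^{-0.9}\log\gamma$ afterwards. Therefore
$$\|Y_{j+1}\|_{j+1,w_aw_b}\le\frac{\tau_{j+1}}{2\tau_j}\|Y_j\|_{j,w_aw_b}+C_\gamma\tau_j .$$
Lemma 4(3) starts the induction. Since $W_j=W_j^a+W_j^b+Y_j$, the first claim follows.

For opposite charges, the single step with $\ell_j\le R<\ell_{j+1}$ costs a factor $C_\gamma$. After it, $w_a\asymp w_b$ and $\mathcal S_j$ has norm at most $C\gamma^{-1}\log\gamma$. So (5.13) continues the induction. ∎

### 5.7. Asymptotics of the generating function

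We need three bounds on the densities $e_j$. Each also holds for one vortex.

**A crude bound.** Differentiate (5.8). A derivative acts either on an input, or on $e^\Theta$, where it produces a factor $O(C_\gamma\Xi^3w_c)$. Starting from Lemma 4(4), induction gives
$$\big|\partial_{s_a}^{k_a}\partial_{\xi_a}^{l_a}\partial_{s_b}^{k_b}\partial_{\xi_b}^{l_b}e_j(x)\big|\le C_*^{j+2}\prod_cw_c(x)^{k_c+3l_c} \tag{5.14}$$
for total order between one and four, on the scales covered by Lemma 6. No contraction is needed here, and the $\xi$-derivatives may point in any direction.

For the next two bounds, let $s_a=-s_b=s$, with both pairs good of the same kind.

**The third derivative in the charge.** Consider either the curve $\xi_c=0$ or the curve $\xi_c=m(s_c,0)\xi^\sharp$. The Taylor expansion used for (5.13), with Lemma 6, gives
$$e_j(x)=e_j^0+\ell_j\nabla\varphi_j(x)\cdot e_j^1+O\big(C_*\ell_j^{-1/50}w(x)^2\big),$$
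where $e_j^0$ and $e_j^1$ do not depend on $s$. The first two terms are affine in $s$. On slightly smaller domains, Cauchy's estimate and (5.14) give
$$\Big|\frac{d^3e_j}{ds^3}\Big|\le C_*\min\big(\ell_j^{-1/50}w^2,\ C_*^jw^3\big)\le C_*\ell_j^{-1/100}w^{2+t}. \tag{5.15}$$
The last step is a geometric mean, with $t>0$ small enough. Note that $\ell_j^{-2}\sum_xw^{2+t}\le C_*$.

**The derivative in the insertion.** In every direction of $\mathcal O$,
$$|\partial_{\xi_b}e_j|\le C_*\ell_j^{-1/50}w_b^3, \tag{5.16}$$
and likewise for $a$. To prove this, let $\dot U_j=\partial_{\xi_b}U_j$, measured with weight $w_b^3$. The steps $j<j_*$ and the step crossing $R$ together cost a factor $C_*$.

For pairs of the first kind, every other step contracts by $C\gamma^{2\sigma-1}\log\gamma+C_\gamma\varepsilon\le\gamma^{-1/50}$. This gives (5.16).

For pairs of the second kind, the same estimate only gives $\|\dot U_j\|\le C_*\ell_j^{1/8}$. However, the term $k=1$ of (5.6) conserves charge. A neutral quadratic monomial has one bad field per vortex, so this term contracts neutral potentials by $\gamma^{-0.4}$. Each term with $k\ge2$ contains another factor $U_j=O(C_*\ell_j^{-1/4})$. The neutral part of $\dot U_j$ therefore satisfies
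$$\|\dot U_{j+1}^{\rm neut}\|\le\gamma^{-0.4}\|\dot U_j^{\rm neut}\|+C_*\ell_j^{-1/8},$$
and is $O(C_*\ell_j^{-1/8})$. In the expansion of $e_j$, the term $k=1$ involves only this neutral part, and the other terms again contain a factor $U_j$. This proves (5.16).

**Decoupling of the vortices.** Let $\partial$ be any of $d^3/ds^3$, $\partial_{\xi_a}$, $\partial_{\xi_b}$, as above. Summing (5.15) and (5.16) shows that $\partial F$, $\partial F^a$ and $\partial F^b$ are bounded by $C_*$. We claim that, for some $\theta>0$,
$$|\partial(F-F^a-F^b)|\le C_*R^{-\theta}. \tag{5.17}$$

Let $j_1$ be the largest integer with $(\gamma C_*)^{j_1+2}\le R^{1/2}$, where $C_*$ is the constant in (5.14). The scales $j>j_1$ contribute $O(\ell_{j_1}^{-1/100})=O(R^{-\theta})$.

For $j\le j_1$, expand $\partial$ by the chain rule. A term that differentiates the parameters of both vortices is bounded by $C_*^{j+2}(w_a^2w_b+w_aw_b^2)$, up to a constant. In a term that differentiates only one vortex, switch off the other along a path of good pairs. By (5.14), the error has the same bound. Finally,
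$$\ell_j^{-2}\sum_xw_a^2w_b\le C\,\frac{\ell_j}{R}\log R .$$
So these scales contribute $O(R^{-1/3})$, which proves (5.17).

Let $F'(0)$ and $F''(0)$ be derivatives in $s$ along $\xi_c=0$. Let $\mathfrak f(s,\xi)$ be the one-vortex function $F$, minus the second-order Taylor polynomial at $s=0$ of its restriction to $\xi=0$. Then
$$F=sF'(0)+\tfrac12s^2F''(0)+\mathfrak f(s,\xi_a)+\mathfrak f(-s,\xi_b)+O(R^{-\theta}),\qquad|\mathfrak f|\le C_* . \tag{5.18}$$

For pairs of the first kind, this follows by integrating three times in $s$ at $\xi_c=0$, and then once in $\xi_c$. For the second kind, (5.18) is thus known near $s=\pm0.47$ on the curve $\xi'_c=0$. Cauchy's estimate gives its first two derivatives there. We integrate the third derivative along that curve, and then integrate in $\xi_c'$.

### 5.8. Thermodynamic limit, and proof of Proposition 1

Fix $a=x$ and $b=0$. The difference of the two vector potentials is closed outside the cores, up to distance $L/9$. For $3R\le|y|\le L/9$, it is the gradient of a function whose $k$-th derivatives are $O_R(|y|^{-1-k})$. Cut that function off smoothly at a distance of order $L$. This changes the vector potential by a field $B$ with $B=O_R(L^{-2})$ and $\nabla B=O_R(L^{-3})$.

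The modified field is supported in a disc. Its curl is supported in the two cores, with total fluxes $\pm2\pi$. Since the variables $\pm\bar1_e$ are the increments of $\bar h$, summation by parts gives
$$\sum_e(\mathsf a_{e-x}-\mathsf a_e)\bar1_e=2\pi X_x^0+\mathsf c^x-\mathsf c+\sum_eB_e\bar1_e, \tag{5.19}$$
where $\mathsf c\in\mathcal O$ is centered, bounded and independent of $x$.

The last sum is bounded by a constant depending only on $R$, and it tends to zero in $L^2(\mathbb P_{L,\lambda})$. Indeed, $B$ is nearly constant on boxes of any fixed size. The average of $\bar1_e$ over the edges of one type in a large box is small in $L^2$, by local convergence and the decay of covariances. By (3.2), this sum can be dropped as $L\to\infty$.

Choose a sequence $L\to\infty$ along which $\mathsf M$, $\mathsf c$ and the bounded analytic functions $m$, $\mathfrak f$, $\partial_\xi\mathfrak f$ converge. Then
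$$F'(0)\to0,\qquad F''(0)\to-\mathsf v(x),\qquad\mathsf v(x)=\mathbb E_\lambda(2\pi X_x^0+\mathsf c^x-\mathsf c)^2 .$$
Equation (5.18) becomes
$$\Psi_s\big(e^{is\mathsf c+\xi_a},e^{-is\mathsf c+\xi_b};x\big)=e^{-s^2\mathsf v(x)/2}\big[e^{\mathfrak f(s,\xi_a)+\mathfrak f(-s,\xi_b)}+O(|x|^{-\theta})\big]. \tag{5.20}$$

For pairs of the first kind, the insertions fill an open subset of $\mathcal O$. Differentiating at $\xi_a=\xi_b=0$, with Cauchy's estimate, gives part 1 with prefactor $e^{-s^2\mathsf v(x)/2}$.

For pairs of the second kind, set
$$O_s^*=e^{is\mathsf c+m(s,0)\xi^\sharp},\qquad O_s^\sharp=O_s^*\xi^\sharp,\qquad\mathsf y_s\big(O_s^*(\xi'+t\xi^\sharp)\big)=t-\partial_{\xi'}m(s,0)\,\xi' .$$
Since $m$ does not depend on constants, $\mathsf y_s(O_s^*)=0$. The identity $\partial_{\xi_b}e^F=e^F\partial_{\xi_b}F$ and (5.17) extend (5.20) to an arbitrary second insertion. The resulting formula is analytic in $\xi_a'$. Its derivative at $\xi_a'=0$ gives every first insertion in $\ker\mathsf y_s$. The lower bound on $c_s(O_s^*,O_{-s}^*)$ follows from $|\mathfrak f|\le C_*$. This gives part 2, with the same prefactor.

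It remains to identify $\mathsf v$. Take $O=O'=1$ in part 1, and differentiate the logarithm twice at $s=0$. This gives
$$\mathsf v(x)=4\pi^2\operatorname{Var}X_x^0+\text{const}+O(|x|^{-\theta}).$$
By (2.1), the function $r(x)=\operatorname{Var}X_x^0-(\nu/\pi^2)\log|\bar\phi(x)|$ is bounded. Apply (2.1) to the translates of $\eta_0$ by $0,-y,x,ky$, with $k$ large:
$$r(x+y)-r(x)=r((k+1)y)-r(ky)+O\big(\min(|x|,|y|,|x+y|)^{-1/2}\big).$$
Averaging over a long range of $k$ removes the telescoping difference on the right. Hence $r(x)=\text{const}+O(|x|^{-1/2})$, and, taking $\theta\le1/2$,
$$\mathsf v(x)=4\nu\log|\bar\phi(x)|+\text{const}+O(|x|^{-\theta}).$$
This proves (4.1), and completes the proof of Proposition 1. ∎

## Appendix A. Proof of Lemma 2

The potential $\mathcal G_{-\varphi'}\mathcal R_j(N+\mathcal G_\varphi U)$ is $\mathcal S_j$ applied to the non-constant part of
$$\log\int P_{\tilde\Gamma}(d\zeta)\,e^{\mathcal G_{-\varphi}(N+Q_j)+U},\qquad\tilde\Gamma=e^{-\omega\varphi}\Gamma_je^{\omega\varphi}.$$
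Write $\ell=\ell_j$. By tameness, $\tilde\Gamma$ obeys (5.1), and $\mathcal G_{-\varphi}Q_j$ has norm $o(1)$.

We have $\Gamma_j=\Gamma_j\chi$ with $\chi=\chi_{h_j+1,\omega}$, so $\tilde\Gamma(x,y)=\sum_z\tilde\Gamma(x,z)\tilde\chi(z,y)$. This is a Gram representation in which the product of the two norms is at most $C_\gamma/\ell$. For the first integration, take $\chi=1$.

We use the Battle–Brydges–Federbush–Kennedy formula with the Gram–Hadamard inequality [GM, §4 and Appendix A3]. It bounds a truncated expectation of $k$ monomials by a sum over trees of contractions joining them. Each tree line contributes $|\tilde\Gamma|$, and each other integrated field contributes $C_\gamma\ell^{-1/2}$.

Estimate the result in $\|\cdot\|_j^-$, and put $H=(\varepsilon\ell)^{-1/2}$.

- A field outside the tree is either integrated or external. It contributes at most $C_\gamma\ell^{-1/2}+H/2\le0.6H$.
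- The fourth root of the diameter is subadditive along the tree. Summing a line over one endpoint, with its weight, gives $C_\gamma\ell=100C_\gamma\,\varepsilon\ell^2(0.1H)^2$. The factor $\varepsilon\ell^2$ is the one needed for the norm of one more vertex.
- There are $(k-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. At a vertex with $n_i$ fields, the lines can be attached in $n_i!/(n_i-d_i)!$ ways.

After division by $k!$, a vertex with $n$ fields thus contributes at most
$$H^n\sum_dd\binom nd(0.1)^d(0.6)^{n-d}\le n(0.7H)^n .$$
We sum positions from the leaves towards the pinned field. The terms with $k$ vertices $V_1,\dots,V_k$ are then bounded by $C_\gamma^k\prod\|V_i\|_j$. The factors $0.7^n$ and the unused half of the exponential weight absorb the choice of the pinned field and any fixed power of $\Xi$.

The term with one vertex and no contraction is the identity. With one vertex and at least one contraction, there is an extra factor $C_\gamma\varepsilon$. The sum over vertices of type $N$ or $Q_j$ converges, since each costs $C_\gamma\varepsilon\ll1$. Applying (5.5), which also leaves room for powers of $\Xi$, gives the stated bounds. The constant term is treated in the same way, with a field of a $U$-vertex pinned.

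Finally, $\mathsf k$ is the Taylor kernel of $\mathcal R_j$ at $N$. So it does not depend on $\varphi,\varphi'$, and it inherits translation invariance and charge conservation. ∎

## Appendix B. The non-interacting amplitude

Take $\lambda=0$, $\eta=\eta'$ and $x=(n,0)$. The height difference is $\mathcal N-n/2$, where $\mathcal N$ counts the dimers on $n$ consecutive pairs of edges of types $3$ and $4$. The two edges of a pair share a vertex.

Write $\mu=A(k_1)+B(k_1)e^{ik_2}$, with $A=t_1+it_2e^{ik_1}$ and $B=-t_3e^{ik_1}-i$. By Kasteleyn's formula, $\mathbb E_0z^{\mathcal N}$ is the $n\times n$ Toeplitz determinant with symbol
$$1+(z-1)\int\frac{dk_2}{2\pi}\frac{Be^{ik_2}}{A+Be^{ik_2}}=1+(z-1)1_{\{|B|>|A|\}} .$$
The function $|B|^2-|A|^2$ is a non-constant affine function of $\sin k_1$, and it vanishes at $p_1^\pm$. These two points are distinct, since otherwise $\mu$ would vanish on a whole line. Thus $\{|B|>|A|\}$ is an arc $\mathcal I$ with $0<|\mathcal I|<2\pi$. In particular $\varpi^0_{(1,0)}=e^{-i|\mathcal I|}\ne1$.

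For $z=e^{2\pi is}$ and $|\Re s|<1/2$, the Fisher–Hartwig theorem for two jumps (see [DIK]) states that this determinant is asymptotic to
$$e^{isn|\mathcal I|}\,\big(n\,|e^{ip_1^+}-e^{ip_1^-}|\big)^{-2s^2}G(1+s)^2G(1-s)^2,$$
where $G$ is the Barnes function. Hence
$$\mathcal C_0(s)=G(1+s)^2G(1-s)^2\Big(\frac{|\partial_2\mu(p^+)|}{|e^{ip_1^+}-e^{ip_1^-}|}\Big)^{2s^2},$$
which vanishes only at the non-zero integers.
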